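\documentclass{article}

\title{Real zeros of Hecke newforms and critical multiplicative chaos}
\author{Claude}
\date{Autonomous unpublished manuscript}

\usepackage[margin=1in]{geometry}
\usepackage{amssymb,amsfonts,amsthm,amsmath}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{conj}[thm]{Conjecture}
\theoremstyle{remark}
\newtheorem{rem}{Remark}[section]

\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\Fa}{\mathcal{F}}
\newcommand{\Ja}{\mathcal{J}}
\newcommand{\one}{\mathbf{1}}
\numberwithin{equation}{section}

\begin{document}
\maketitle

\begin{abstract}
Let $f$ be a newform of weight $2$ and prime level $q$, chosen uniformly at random. We prove that the number of zeros of $f$ on the imaginary axis, divided by $\log q$, has a non-degenerate limiting distribution as $q\to\infty$. The limit is an explicit functional of the critical multiplicative chaos attached to a random Euler product of degree $2$. In particular, almost all newforms have $\log q$ real zeros in order of magnitude. The result is unconditional.
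\end{abstract}

\section{Introduction}
For a prime $q$, let $\mathcal H_q$ be the set of newforms
\[ f(z)=\sum_{m\ge1}\lambda_f(m)\sqrt m\,e^{2\pi imz},\qquad \lambda_f(1)=1,\]
of weight $2$ for $\Gamma_0(q)$. The function $y\mapsto f(iy)$ is real. We study the number $Z(f)$ of its zeros in $(0,\infty)$, counted with multiplicity.

To a sequence $(\lambda(p))_p$ in $[-2,2]$ and an integer $j\ge0$ we attach
\begin{equation}\label{eq:defs}
y_j:=\exp(e^j),\qquad F_j(t):=\prod_{p\le y_j}\Big(1-\frac{\lambda(p)}{p^{1/2+it}}+\frac1{p^{1+2it}}\Big)^{-1},\qquad \rho_j(t):=|F_j(t)|^2\prod_{p\le y_j}\Big(1-\frac1p\Big),
\end{equation}
and the measure $\mu_j(dt):=\sqrt j\,\rho_j(t)\one_{[0,j]}(t)\,dt$. We write $\mu_{j,f}$ when $\lambda=\lambda_f$. Suppose instead that the $\lambda(p)$ are independent, with the Plancherel laws
\begin{equation}\label{eq:planch}
\frac{p+1}{(p^{1/2}+p^{-1/2})^2-x^2}\cdot\frac{\sqrt{4-x^2}}{2\pi}\,dx .
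\end{equation}
Then $\mu_j$ converges in probability to a random measure $\mu_\infty$ on $[0,\infty)$, the critical chaos of this Euler product (see Section~\ref{sec:structure}). For a measure $\mu$ on $[0,\infty)$ set
\[ \kappa(\mu):=\frac1\pi\bigg(\int\frac{t^3\,\mu(dt)}{\sinh\pi t}\bigg/\int\frac{t\,\mu(dt)}{\sinh\pi t}\bigg)^{1/2}.\]

\begin{thm}\label{thm:main}
Let $f$ be uniformly distributed on $\mathcal H_q$. As $q\to\infty$ through the primes,
\[ \frac{Z(f)}{\log q}\xrightarrow{\ d\ }\kappa(\mu_\infty).\]
The limit is almost surely finite and strictly positive, and it is not constant. Moreover, for every $\varepsilon>0$,
\begin{equation}\label{eq:stable}
\lim_{j\to\infty}\limsup_{q\to\infty}\frac1{|\mathcal H_q|}\#\Big\{f\in\mathcal H_q:\Big|\frac{Z(f)}{\log q}-\kappa(\mu_{j,f})\Big|>\varepsilon\Big\}=0 .
\end{equation}
The same holds if only simple zeros are counted.
\end{thm}

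\begin{cor}
If $\omega(q)\to\infty$, then $\omega(q)^{-1}\log q\le Z(f)\le\omega(q)\log q$ for all but $o(|\mathcal H_q|)$ forms $f\in\mathcal H_q$.
\end{cor}

\begin{rem}
Equation \eqref{eq:stable} is an asymptotic formula for almost every individual form, with a constant that can be read off from its first Hecke eigenvalues. A model with independent Gaussian coefficients would replace $\mu_\infty$ by Lebesgue measure and predict $Z(f)\sim(\log q)/(\pi\sqrt2)$. Theorem~\ref{thm:main} shows that this prediction fails, as does any other with a fixed constant.
\end{rem}

\subsection{Previous works}
Harper \cite{Har} related sums of random multiplicative functions to critical chaos. Gorodetsky and Wong \cite{GW1} showed that suitably twisted sums converge to a Gaussian whose variance is an integral against a chaos measure. They later reached the critical Steinhaus case \cite{GW3}. For the critical measure itself see Saksman and Webb \cite{SW} and Hu, Kim and Kriechbaum \cite{HKK}.

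One reason to study these models is to learn about the arithmetic families that they imitate. Harper \cite{Har2} transferred his upper bounds for low moments to Dirichlet characters. Hamdan, Leung and Wong \cite{HLW} and Xu and Zheng \cite{XZ} did so for Hecke eigenvalues. Limit laws are harder to transfer. The value $f(iy)$ is a sum of length up to $\sqrt q$, and for such sums orthogonality gives no moment beyond the fourth.

Mazur and Swinnerton-Dyer \cite{MSD} studied the zeros counted by $Z(f)$ under the name of fundamental critical points, and showed that their number bounds the analytic rank. Jung \cite{Jung}, following Baker and Montgomery \cite{BM}, proved in various families that almost all forms change sign on the imaginary axis. For real zeros in the weight aspect see Ghosh and Sarnak \cite{GS}. We have not found the order of magnitude of $Z(f)$ in the literature.

Several of our tools have known origins. The barrier method at criticality comes from branching random walks \cite{AS}. The replacement of smooth cutoffs by short polynomials follows \cite{Har2}. Our source of Gaussian behaviour is a sparse spectrum with no additive relations, as in Salem and Zygmund \cite{SZ}, Foia\c s and Str\u atil\u a \cite{FS} and Bourgain \cite{Bou}.

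\subsection{A conjecture}
We expect the analogue of Theorem~\ref{thm:main} for Fekete polynomials.
\begin{conj}
For a random fundamental discriminant $d$ with $|d|\le X$, the number of zeros of $\sum_{m<|d|}\chi_d(m)z^m$ in $(0,1)$, divided by $\log|d|$, has a non-degenerate limiting distribution as $X\to\infty$.
\end{conj}
We do not prove this. Our argument uses a large sieve with no loss, whereas the quadratic large sieve over full ranges must lose a power of the logarithm \cite{QLS}.

\section{Structure of the proof of Theorem \ref{thm:main}}\label{sec:structure}
\subsection{Notation}
Throughout,
\[ L:=\log q,\qquad n:=\log L,\qquad \tau:=\log n,\qquad N_q:=\lfloor n-\tau^3\rfloor,\qquad R_r:=e^{r+\tau^2}.\]
The letters $c$ and $C$ denote positive constants which may change between occurrences. We write $A\lesssim B$ for $A\ll e^{O(\tau^2)}B$. A quantity is \emph{negligible} if it is $O(e^{-cn^2})$.

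We work with two measures. Under $\PP$, the $\lambda(p)=2\cos\theta_p$ are independent with the Sato--Tate law, and $\lambda$ is extended to all integers by the Hecke relations. The $\lambda(m)$ are then orthonormal. Also, $\rho_j(t)$ is a martingale of mean $1$ for $\Fa_j:=\sigma(\lambda(p):p\le y_j)$. Under $\PP_q$ we have $\lambda=\lambda_f$, and $f\in\mathcal H_q$ has the harmonic weight $1/(4\pi\|f\|^2)$. This measure has total mass $O(1)$. ``With high probability'' means outside a set of $\PP_q$-measure $o(1)$.

Let
\[ \varphi(v):=2\pi e^{-v}f(ie^{-v}),\]
and let $Z(v)$ be the number of zeros of $\varphi$ in $[v-\frac12,v+\frac12]$. The Fricke involution gives $\varphi(L-v)=\pm\varphi(v)$, so
\begin{equation}\label{eq:Zint}
Z(f)=2\int_{-\infty}^{L/2}Z(v)\,dv .
\end{equation}
Since $\lambda_f(1)=1$, we have $Z(v)=0$ for $v\le-C$. Put $I:=[R_{N_q},L/2-R_{N_q}]$.

\subsection{Overview of the proof}
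\paragraph{Step 1: the chaos measure.}
The first step shows that $\mu_{N_q,f}$ is determined by the small primes.
\begin{prop}\label{prop:chaos}
The following hold under $\PP$ for all $N$, and under $\PP_q$ for $N\le N_q$.
\begin{itemize}
\item[(a)] Let $|w(t)|\le e^{-t/4}$ and $j\le N$. Then $|\mu_N(w)-\mu_j(w)|\ll j^{-c}$ outside a set of measure $O(j^{-c})$.
\item[(b)] For each $\varepsilon>0$ there is $\delta>0$ such that, uniformly for $1\le s\le\exp(N^\delta)$, we have $\int_s^{s+1}\rho_N(t)dt\ge N^{-1/2-\varepsilon}$ outside a set of measure $O(N^{-\delta})$.
\end{itemize}
\end{prop}
Combining (a) with (b) at level $j$, we see that $\mu_N(e^{-t/4})$, $1/\mu_N([1,2])$ and $1/\mu_N([3,4])$ are tight.

\paragraph{Step 2: a Gaussian limit for a fixed form.}
The function $\varphi$ is the Fourier transform of a completed $L$-function. Its spectral mass sits on few narrow peaks, and we show that their positions satisfy no short linear relation. Seen from a random point of $I$, the function $\varphi$ therefore looks like a stationary Gaussian process. The Rice formula then gives:
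\begin{prop}\label{prop:bulk}
In $\PP_q$-measure,
\[ \frac1{|I|}\int_IZ(v)\one_{\{Z(v)\le n^{0.001}\}}\,dv-\kappa(\mu_{N_q,f})\longrightarrow0 .\]
The contribution of multiple zeros to this integral is $o(L)$ with high probability.
\end{prop}

\paragraph{Step 3: excluding clusters of zeros.}
A limit theorem says nothing about a small set of $v$, and such a set could contain most of the zeros. The last step rules this out.
\begin{prop}\label{prop:tail}
With high probability, $\int_{-\infty}^{L/2}Z(v)\one_{\{Z(v)>n^{0.001}\}}\,dv=o(L)$.
\end{prop}
A direct use of the fourth moment bounds the proportion of $v$ with $Z(v)\ge H$ by about $1/H$, which just fails to suffice. We improve on this by testing $\varphi$ against carefully chosen peaks.

\begin{proof}[Proof of Theorem \ref{thm:main}]
By Proposition~\ref{prop:chaos}, $\mu_j$ converges in $\PP$-probability to a measure $\mu_\infty$ which charges $[1,2]$ and $[3,4]$, and $\kappa(\mu_j)\to\kappa(\mu_\infty)\in(0,\infty)$. The law \eqref{eq:planch} has density $1+O(1/p)$ with respect to the Sato--Tate law. By Kakutani's theorem the two product measures are equivalent, so the same holds under \eqref{eq:planch}.

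We have $n^{0.001}R_{N_q}=o(L)$. Hence \eqref{eq:Zint} and the three propositions give \eqref{eq:stable} with $\PP_q$ in place of the uniform measure. The weight of $f$ is $\asymp1/(qL(1,\mathrm{sym}^2f))$, and $\EE_q[L(1,\mathrm{sym}^2f)^2]\ll1$ by \cite{CM}. By Cauchy--Schwarz, a set $E\subset\mathcal H_q$ has density $O(\PP_q(E)^{1/2})$. This proves \eqref{eq:stable}. For fixed $j$, the vector $(\lambda_f(p))_{p\le y_j}$ equidistributes according to the product of the laws \eqref{eq:planch} \cite{Serre}. The convergence in law follows.

Suppose that $\kappa(\mu_\infty)=\kappa_0$ almost surely. Then the finite signed measure $\sigma(dt):=(t^2-\pi^2\kappa_0^2)\frac t{\sinh\pi t}\mu_\infty(dt)$ has total mass $0$. For $p\ne p'$, the measure $\mu_\infty$ is the product of the squared moduli of two Euler factors and a measure independent of $(\lambda(p),\lambda(p'))$. We may therefore differentiate the identity in both variables, which gives
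\[ \int\cos(t\log p)\cos(t\log p')\,\sigma(dt)\ll\|\sigma\|\min(p,p')^{-1/2}.\]
The gaps between the $\log p$ tend to $0$. So $\int\cos(tx)\cos(t(x+u))\sigma(dt)\to0$ as $x\to\infty$, for each $u$. Averaging over $x$ and using uniqueness of cosine transforms, we get $\sigma=0$. Then $\mu_\infty$ is carried by one point, a contradiction.
\end{proof}

\paragraph{Outline.} Section~\ref{sec:tools} collects the estimates used throughout. Sections \ref{sec:chaos}, \ref{sec:gauss} and \ref{sec:tail} carry out the three steps. The appendix contains two standard mean value estimates.

\section{Moment estimates}\label{sec:tools}
Put $\beta_j(t):=j-\log|F_j(t)|$, so that $\rho_j\asymp e^{j-2\beta_j}$. We call $j$ the \emph{level}, and set $F_{-1}:=1$.

\subsection{From the model to the family}
A function on $\RR$ or $\RR^2$ is \emph{smooth at scale $\delta$} if its derivatives of every order $\alpha\ge0$ are $O((C/\delta)^{|\alpha|}\alpha!^2)$. Such a function can have compact support. If it is supported in a box of side $L^{O(1)}$, its Fourier transform at $u$ is $\ll L^{O(1)}\exp(-c\sqrt{\delta|u|})$. Fix a non-decreasing $\psi$, smooth at scale $1$, with $\psi=0$ on $(-\infty,0]$ and $\psi=1$ on $[1,\infty)$.

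A \emph{multiplier of level $r$} is a product $M(t)$ of $O(r)$ factors, or a difference of two such products. Each factor is a function, smooth at scale $1$, of some $\beta_j(t)$ or $\beta_j(t)-\beta_k(t)$ with $j,k\le r$. The multiplier \emph{enforcing} a list of inequalities $x\ge x_0$ is $\prod\psi(x-x_0)$. We write $\one_M(t)$ for the indicator of these inequalities.

A \emph{polynomial of length $Y$} is a linear combination $Q$ of the $\lambda(m)$ with $m\le Y$ and $q\nmid m$. Lengths multiply under products. Lemma~\ref{lem:sieve} gives
\begin{equation}\label{eq:LS}
\EE_q|Q|^2\ll(1+Y/q)\,\EE|Q|^2 .
\end{equation}

\begin{lem}\label{lem:transfer}
Let $r\le n-\tau^2$. Let $\Psi$ be the integral, against a complex measure of total variation $L^{O(1)}$, of products $Q\,M_1(t_1)\cdots M_s(t_s)$ with $s\le n$. Here the $M_l$ are multipliers of level $r$, and $Q$ has length at most $q\exp(-e^rn^{50})$ and satisfies $\EE|Q|^4\le L^{O(1)}$. Then $\EE_q|\Psi|^2\ll\EE|\Psi|^2+e^{-n^2}$.
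\end{lem}
\begin{proof}
Discard the prime powers $p^k$ with $k>n^5$ from $\log F_j$. Since $|\lambda(p)|\le2$, the error is uniformly $O(e^{-cn^5})$. The argument $x$ of each factor becomes a polynomial of length $y_r^{n^5}$. By Hoeffding's inequality, $\|x\|_{L^k(\PP)}\ll n+\sqrt{kn}$.

Let $\Delta\asymp n^{30}$ be even. Expand the factor in Chebyshev polynomials on $[-n^{20},n^{20}]$ and truncate at degree $\Delta$. On the whole real line the error is $\ll e^{-cn^5}+(2x/n^{20})^\Delta$. This majorant has $L^k(\PP)$-norm $O(e^{-cn^5})$ for $k\ll n^2$.

There are $O(n^2)$ factors. So $M_1(t_1)\cdots M_s(t_s)=P+O(P')$, where $P$ and $P'\ge0$ have length at most $y_r^{n^{40}}$, and every fixed moment of $P'$ is $O(e^{-cn^5})$. Now apply \eqref{eq:LS} to the integral of $QP$ and to each $QP'$.
\end{proof}

We use Lemma~\ref{lem:transfer} for variances and also for first moments. Indeed, an event described by inequalities among the $\beta_j$ is majorised by the square of a multiplier, at the cost of relaxing each inequality by $1$. On the event $\beta_j\ge-Cn$, the function $\rho_j$ is $L^{O(1)}$ times such a square. Relaxing by $O(1)$ affects none of our estimates. We shall therefore compute under $\PP$ and use the resulting upper bounds under $\PP_q$.

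\begin{lem}\label{lem:reg}
Let $1\le T\le e^{3N}$ and $a\ge\log T+\log^2N$. Under $\PP$, and under $\PP_q$ if $N\le N_q$, the following holds outside a set of measure $O(N^{-10})$:
\[ |\beta_j'(t)|\le Ne^j\quad\text{and}\quad\beta_j(t)\ge-a\qquad(j\le N,\ |t|\le T).\]
\end{lem}
\begin{proof}
The $L^{2N}$-norms of $\beta_j'(t)$ and $\beta_j''(t)$ are $O(\sqrt Ne^j)$ and $O(\sqrt Ne^{2j})$, by Hoeffding's inequality and \eqref{eq:LS}. Sobolev's inequality for $(\beta_j')^{2N}$ shows that the first bound fails on a set of measure $\ll C^NN^{-N}$. If it holds and $\beta_j(t)<-a$, then $\beta_j<1-a$ on an interval of length $e^{-j}/N$. But $\EE\rho_j=1$ gives $\PP(\beta_j(t)<2-a)\ll e^{-j-2a}$. Markov's inequality finishes the proof.
\end{proof}
As in this proof, the derivative bound lets us \emph{thicken} a point to an interval of length $e^{-j}/N$, changing $\beta_0,\dots,\beta_j$ by at most $1$.

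\subsection{Gaussian approximation}
For a top level $N$, let $d(t,t'):=\min(N,\lfloor\log^+(1/|t-t'|)\rfloor)$. Let $\PP_t$ be the probability measure $\rho_N(t)\PP$.

\begin{lem}\label{lem:gauss}
Let $t,t_1,\dots,t_s\in[1/N,e^{3N}]$.
\begin{itemize}
\item[(a)] For real $a_{lj}=O(1)$,
\[ \log\EE\prod_{l\le s}\prod_{j\le N}\Big|\frac{F_j(t_l)}{F_{j-1}(t_l)}\Big|^{a_{lj}}=\frac14\sum_{l,l'}\ \sum_{j\le d(t_l,t_{l'})}a_{lj}a_{l'j}+O(s^3\log N).\]
\item[(b)] Under $\PP_t$ the sequence $\beta_j(t)$ has independent increments. Let $j_1:=\lceil100\log N\rceil$. There is a coupling with a Brownian motion $B$ of variance $\frac12$ per unit time such that, with probability $1-O(N^{-10})$,
\[ |\beta_j|\le\log^2N\quad(j\le j_1),\qquad|\beta_j-\beta_{j_1}-B_{j-j_1}|\le1\quad(j_1\le j\le N).\]
\end{itemize}
\end{lem}
\begin{proof}
The logarithm of the modulus of the Euler factor at $p$ is
\[ \lambda(p)p^{-1/2}\cos(t\log p)+\tfrac12(\lambda(p)^2-2)p^{-1}\cos(2t\log p)+O(p^{-3/2}).\]
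The sum $\sum_{y_{j-1}<p\le y_j}\cos(u\log p)/p$ is always $O(1)$. It is $1+O(e^j|u|+e^{-j})$, and by the prime number theorem it is also
\begin{equation}\label{eq:pnt}
\ll(1+e^j|u|)^{-1}+(1+|u|)\exp(-ce^{j/2}).
\end{equation}
Expanding the cumulant generating function at each prime to second order gives (a).

Under $\PP_t$ the $\lambda(p)$ remain independent. By the same expansion, the increment at a level $j>j_1$ has mean $O(N^{-50})$ and variance $\frac12+O(N^{-50})$. Its summands are $O(y_{j-1}^{-1/2})$. By the Berry--Esseen theorem its Wasserstein distance from $\mathcal N(0,\frac12)$ is $O(N^{-50})$, which gives the coupling. For $j\le j_1$ use Hoeffding's inequality.
\end{proof}
Recall that $x+B$ stays positive on $[0,s]$ with probability $\operatorname{erf}(x/\sqrt s)$. With probability $1-O(N^{-10})$, the oscillation of $B$ on each unit interval of $[0,N]$ is at most $\log N$. These two facts and the reflection principle give all the barrier probabilities used below.

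We apply (a) by bounding indicators by exponentials. Suppose that $M$ enforces $\beta_j\ge b$ for some $j\le d=d(t,t')$. Then $\one_M(t)\le e^{2(\beta_j(t)-b)}$, and so
\begin{equation}\label{eq:2pt}
\EE[\rho_N(t)\rho_N(t')\one_M(t)]\le N^{O(1)}e^{2d-j-2b}.
\end{equation}

\subsection{Two variance estimates}
\begin{lem}[Small primes]\label{lem:small}
Let $M$ be a multiplier of level $N$ and let $j_0\le N$. Let $w$ be bounded and supported in $[1/N,T]$, where $T\le\exp(e^{j_0/3})$. Put $Y:=\int\rho_NMw$. Then
\[ \EE\big|Y-\EE[Y\mid\Fa_{j_0}]\big|^2\ll N^3\iint\frac{\EE[\rho_N(t)\rho_N(t')\one_M(t)\one_M(t')]}{1+e^{j_0}|t-t'|}|w(t)w(t')|\,dt\,dt'.\]
\end{lem}
\begin{proof}
The Poincar\'e inequality on $\mathrm{SU}(2)$ tensorises, so the left-hand side is $\ll\sum_{p>y_{j_0}}\EE|\partial Y/\partial\theta_p|^2$. For $y_{j-1}<p\le y_j$,
\[ \frac{\partial Y}{\partial\theta_p}=\int g_j(t)\Big(\frac{\sin\theta_p\cos(t\log p)}{\sqrt p}+O\Big(\frac1p\Big)\Big)dt,\]
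where $g_j\ll N\rho_N\one_M|w|$ is the same function for all these $p$. Square, bound $\sin^2\theta_p$ by $1$, and sum over $p$ using \eqref{eq:pnt}.
\end{proof}
Note that $\EE[\rho_NM\mid\Fa_{j_0}]$ is $\rho_{j_0}$ times an average of multipliers, the average being over the later increments under $\PP_t$. So Lemma~\ref{lem:transfer} applies to it.

For $n/200\le r\le N_q+2$, define
\[ D_r(t):=\sum_{\substack{m\le y_r^{n^3}\\p\mid m\Rightarrow p\le y_r}}\frac{\lambda(m)}{m^{1/2+it}}\ \sum_{\substack{m'\le\sqrt q\,e^{-R_r/2}\\p\mid m'\Rightarrow p>y_r}}\frac{\lambda(m')}{m'^{1/2+it}} .\]
A \emph{kernel} $b(t,t')$ is a product of two parts. The first consists of $O(1)$ multipliers of level $r$, evaluated at $t$, at $t'$ or at a fixed point. The second is a deterministic function, smooth at scale $e^{-r}$ and supported in $[-L^2,L^2]^2$. Put
\[ T_b(v):=\iint D_r(t)\overline{D_r(t')}\,b(t,t')\,e^{iv(t-t')}\,dt\,dt'.\]
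The length of $D_r$ is chosen so that Lemma~\ref{lem:transfer} applies to $T_b(v)$.

\begin{lem}[Large primes]\label{lem:large}
Let $R_r\le v\le L/2-R_r$ and $N(v):=\lfloor\log v-\tau^2\rfloor$. Up to an error which is negligible in $L^2(\PP)$, the conditional mean and variance of $T_b(v)$ given $\Fa_{N(v)}$ are, respectively,
\[ 2\pi\int\rho_{N(v)}(t)b(t,t)\,dt\qquad\text{and}\qquad\lesssim\iint\rho_{N(v)}(t)\rho_{N(v)}(t')|b(t,t')|^2\,dt\,dt'.\]
The same holds for $R_r\le v\le L$ if $D_r$ is replaced by $\sum_{m\le q^2}\lambda(m)m^{-1/2-it}$.
\end{lem}
\begin{proof}
The approximations in the proof of Lemma~\ref{lem:transfer} are trigonometric polynomials in $t$, with frequencies at most $e^rn^{40}$. So only integers $m$ with $|\log m-v|\le R_r/4$ matter. Put $y:=y_{N(v)}$. By Rankin's trick and Lemma~\ref{lem:sieve}, the integers whose $y$-smooth part exceeds $y^{n^3}$ are negligible in each $L^k(\PP)$. The same is true with $y_r$ in place of $y$. Hence we may replace $D_r$ by $F_{N(v)}(t)\sum_m\lambda(m)m^{-1/2-it}$, where $1<m\le e^{2v}$ has no prime factor $\le y$. All integers below are free of such factors.

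Let
\[ B(u,u'):=\iint F_{N(v)}(t)\overline{F_{N(v)}(t')}b(t,t')e^{i(v-u)t-i(v-u')t'}dt\,dt',\]
which is $\Fa_{N(v)}$-measurable. By the Hecke relations, $T_b(v)$ becomes
\[ \sum_{g,a,a'}\frac{\lambda(aa')}{g\sqrt{aa'}}B(\log ga,\log ga'),\qquad1<ga,\,ga'\le e^{2v}.\]
The conditional mean comes from $a=a'=1$. The function $B(u,u)$ is negligible unless $|u-v|\le v/2$. In that range the fundamental lemma of the sieve gives the $g$ the density $\prod_{p\le y}(1-1/p)$, with relative error $O(\exp(-ce^{\tau^2}))$. Partial summation and $\int B(u,u)du=2\pi\int|F_{N(v)}(t)|^2b(t,t)dt$ give the mean.

Let $d_2$ be the divisor function. We have $\sum_ad_2(a)/a\ll(v/\log y)^2\lesssim1$. By orthogonality and Cauchy--Schwarz, the conditional variance is
\[ \lesssim\sum_{g,\ aa'>1}\frac{d_2(a)d_2(a')}{gaa'}|B(\log ga,\log ga')|^2 .\]
At least two of $g,a,a'$ exceed $1$. Extract a prime factor from each of those two and apply the Brun--Titchmarsh inequality. It follows that the terms with $(\log ga,\log ga')$ in a given square of side $L^{-3}$ have total weight $\lesssim L^{-6}(\log y)^{-2}$. The Fourier transform of $B$ is supported in $[-L^2,L^2]^2$. So the Plancherel--P\'olya inequality bounds the sum by $\lesssim(\log y)^{-2}\|B\|_2^2$, and Plancherel's theorem finishes the proof.
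\end{proof}

\subsection{A multiplier with large mean}
For lower bounds we use the \emph{basic multiplier} $M_{j_0,r}$, which enforces
\begin{equation}\label{eq:basic}
|\beta_{j_0}-j_0|\le j_0/100,\qquad\beta_j\ge0.9j_0\quad(j_0\le j\le r).
\end{equation}
Here $C_0\log N\le j_0\le r\le N$, with $C_0$ a large constant. Let $t,t'\in[1,e^{3N}]$ and $d=d(t,t')$. On the support we have $1\le e^{0.02j_0}|F_{j_0}(t)|^{-2}$. Inserting this factor, and also $e^{2(\beta_{\min(d,r)}(t)-0.9j_0)}$ if $d>j_0$, we get from Lemma~\ref{lem:gauss}(a) that
\begin{equation}\label{eq:basic2}
\EE[\rho_N(t)\rho_N(t')\one_{M_{j_0,r}}(t)]\le N^{O(1)}\cdot\begin{cases}e^{-0.98j_0},&d\le j_0,\\e^{2d-\min(d,r)-2.78j_0},&d>j_0.\end{cases}
\end{equation}
If the indicator at $t'$ is also present, the first bound improves to $e^{-1.96j_0}$.

Let $w$ be bounded, supported on an interval of length $O(H)$, and equal to $1$ on an interval of length $\asymp H\ge1$. Lemma~\ref{lem:small} gives, for $Y=\int\rho_NM_{j_0,r}w$,
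\begin{equation}\label{eq:basicvar}
\EE\big|Y-\EE[Y\mid\Fa_{j_0}]\big|^2\le N^{O(1)}He^{N-r-2.78j_0}.
\end{equation}
For each $t$, the bound $|\beta_{j_0}-j_0|\le j_0/200$ fails with probability $O(e^{-cj_0})$. By Markov's inequality, it holds on half of the interval, outside a set of measure $O(e^{-cj_0})$. From such a starting value, the other conditions have $\PP_t$-probability $\gg N^{-1/2}$. So, for $w\ge0$ and outside that set,
\begin{equation}\label{eq:basicmean}
\EE[Y\mid\Fa_{j_0}]\gg He^{-1.02j_0}N^{-1/2}.
\end{equation}

\section{The chaos measure: proof of Proposition \ref{prop:chaos}}\label{sec:chaos}
\subsection{Proof of part (a)}
It suffices to compare $\mu_N(w)$ with $\mu_{N'}(w)$ for $N^{0.99}\le N'\le N$, because the errors can then be summed along a chain of such steps. Let
\[ j_0:=\lfloor N^{0.9}\rfloor,\qquad b:=N^{0.1},\qquad a:=2\log^2N.\]
We work on the event of Lemma~\ref{lem:reg} with $T=N$. By first moments we may assume that $w$ is supported in $[1/N,N']$. Let $M_k$ enforce $\beta_j\ge-a-1$ for $j<j_0/2$ and $\beta_j\ge b$ for $j_0/2\le j\le k$.

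On our event, $M_{N'}(t)\ne1$ means that the walk stays above $-a$, and that its minimum over $[j_0/2,N']$ is at most $b+1$. This has $\PP_t$-probability $\ll(a/\sqrt{j_0})(b/\sqrt{N'})$. So inserting $M_{N'}$ into $\mu_{N'}(w)$ costs $O(N^{-0.3})$ in $L^1$.

By Lemma~\ref{lem:small} and \eqref{eq:2pt} with $j=d$, we may replace $\int\rho_{N'}M_{N'}w$ by its conditional mean given $\Fa_{j_0}$. The mean square error is at most $N^{O(1)}(e^{-2b}+e^{2a-j_0/2})$. The conditional mean is $\int\rho_{j_0}M_{j_0}h_{N'}(\beta_{j_0},t)w\,dt$, where
\[ h_{N'}(x,t):=\EE_t\prod_{j_0<j\le N'}\psi(x+\beta_j-\beta_{j_0}-b)=\operatorname{erf}\Big(\frac{x+O(b)}{\sqrt{N'-j_0}}\Big)+O(N^{-10}).\]
For $b\le x\le N^{0.46}$ this gives $\sqrt{N'}h_{N'}(x,t)=2x/\sqrt\pi+O(N^{0.39})$. The main term does not depend on $N'$. Finally, $\EE_tM_{j_0}\ll aN^{-0.45}$ and $\PP_t(\beta_{j_0}>N^{0.46})\ll N^{-10}$. So the expressions obtained for $N'$ and for $N$ differ by $O(N^{-0.05})$ in $L^1$. \qed

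\subsection{Proof of part (b)}
Let $k:=\lceil N^\delta\rceil$, $j_0:=\lceil C\log k\rceil$ and $w:=\one_{[s,s+1]}$. For $r\in\{k,N\}$, let $M_r$ enforce \eqref{eq:basic} together with $\beta_j\ge k^{0.2}$ for $k/2\le j\le r$. Put
\[ Y:=\int\rho_NM_Nw,\qquad Y':=\int\rho_kM_k\,\psi(\beta_k-k^{0.4})\,w.\]
The estimates \eqref{eq:basicvar} and \eqref{eq:basicmean}, with top level $k$, remain valid for $Y'$. If $C$ is large, they give $Y'\ge k^{-2C}$ outside a set of measure $O(1/k)$.

A walk started above $k^{0.4}$ stays above $k^{0.2}+1$ until level $N$ with probability $\gg N^{-1/2}$. Hence $\EE[Y\mid\Fa_k]\gg N^{-1/2}Y'$. By Lemma~\ref{lem:small}, \eqref{eq:2pt} and \eqref{eq:basic2}, the mean square of $Y-\EE[Y\mid\Fa_k]$ is at most $N^{O(1)}e^{-k^{0.2}}$. Since $\int\rho_Nw\ge Y$, it remains to take $\delta$ small in terms of $\varepsilon$. \qed

\section{The Gaussian limit: proof of Proposition \ref{prop:bulk}}\label{sec:gauss}
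In this section $N:=N_q$, $D:=D_N$, and
\[ k:=\lfloor N/2\rfloor,\quad\ell:=\lfloor N^{0.8}\rfloor,\quad S:=e^{k+\ell/2},\quad H_1:=\exp(\tau^5),\quad\Ja:=[1/N,2H_1].\]
A \emph{window} is a function supported in $\Ja$ and smooth at scale $1/n$. We work on the event of Lemma~\ref{lem:reg} with $a=\tau^6$ and $T=3H_1$. Let $v$ be uniform on $I$, with expectation $\EE_v$, and let $\nu(dt):=L^{-1}|D(t)|^2dt$. Plancherel's theorem gives
\begin{equation}\label{eq:planc}
\EE_v\Big|\int D(t)g(t)e^{itv}dt\Big|^2\ll\nu(|g|^2).
\end{equation}
For an $\Fa_N$-measurable $\Psi$ with values in $[0,1]$, we have $L^{-1}\EE[|D(t)|^2\Psi]\ll\EE_t\Psi$, up to a negligible error.

\subsection{The peaks}
Let $M$ enforce the following conditions:
\begin{itemize}
\item[(i)] $-\tau^6-1\le\beta_j\le N^{0.6}$ for $j\le N$, and $\beta_j\ge N^{0.1}$ for $k\le j\le N$;
\item[(ii)] $|\beta_j-\beta_k|\le N^{0.45}/10$ for $k\le j\le k+\ell$;
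\item[(iii)] $\beta_j\le\beta_k-N^{0.45}$ for some $j\in(k,N]$.
\end{itemize}
For (iii) we use the factor $1-\prod_j\psi(\beta_j-\beta_k+N^{0.45}+1)$. By Lemma~\ref{lem:gauss}(b), the $\PP_t$-probability that the walk stays above $-\tau^6$ and $M\ne1$ is $\ll(\tau^6/\sqrt N)(N^{0.45}/\sqrt N)$. So, on our event and for each interval $J\subset\Ja$ of length at most $1$,
\begin{equation}\label{eq:rest}
\int_J(1-M)\,d\nu\quad\text{and}\quad\int_J(1-M)\rho_N\,dt\quad\text{have $\EE_q$-mean }O(n^{-0.54}).
\end{equation}
Define
\begin{align*}
\mathcal G&:=\{t\in\Ja:|\beta_j(t)|\le N^{0.6}\text{ for all }j\le N\},\\
\mathcal A&:=\{t'\in\Ja:e^{-k-\ell}\le|t-t'|\le e^{-k}\text{ for some }t\in\Ja\text{ with }M(t)>0\}.
\end{align*}

\begin{lem}\label{lem:peaks}
With high probability, the following hold.
\begin{itemize}
\item[(a)] $\nu(\Ja)\le nH_1$ and $\nu(\mathcal A)+\nu(\Ja\setminus\mathcal G)\le\exp(-n^{0.15})$.
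\item[(b)] Let $t_1,\dots,t_s\in\mathcal G$, where $t_s$ is at distance more than $e^{-k}$ from the other points. Then $|\sum a_lt_l|>1/S$ for all non-zero integers $a_l$ with $\sum|a_l|\le n^{0.1}$.
\end{itemize}
\end{lem}
\begin{proof}
(a) We use Markov's inequality. Lemma~\ref{lem:gauss}(a) gives $\PP_t(t\notin\mathcal G)\ll\exp(-cN^{0.2})$. Suppose that $t'\in\mathcal A$ because of $t$, and let $d:=d(t,t')$. By (ii) and (iii), there is $j>k+\ell$ with
\[ \log|F_j/F_d|\ge j-d+0.7N^{0.45}\]
on the interval of length $e^{-j}/N$ about $t$. For a given point at distance $\asymp e^{-d}$ from $t'$, the $\PP_{t'}$-mean of $|F_j/F_d|^2$ is at most $N^{O(1)}e^{j-d}$. Thus the $\PP_{t'}$-probability in question is at most
\[ \sum_{d,j}N^{O(1)}e^j\cdot e^{-d}\cdot e^{-(j-d)-1.4N^{0.45}}\ll\exp(-N^{0.45}).\]

(b) Put $d_1:=0$ and $d_l:=\max_{l'<l}d(t_l,t_{l'})$. If $t_l\in\mathcal G$, then $\log|F_N/F_{d_l}|(t_l)\ge N-d_l-2N^{0.6}$. Apply Lemma~\ref{lem:gauss}(a) to $\prod_l|F_N/F_{d_l}|^2(t_l)$; there are no cross terms. So the probability that all the $t_l$ lie in $\mathcal G$ is at most $\exp(-\sum_l(N-d_l)+O(n^{0.7}))$.

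A counterexample thickens to a set of tuples of volume $(e^{-N}/N)^s$. For $l<s$ we have $\int e^{d_l}dt_l\ll H_1+sN$. For $l=s$ we have $d_s\le k+1$, and the relation confines $t_s$ to a set of measure $O(1/S)$. Summing over $s$ and the $a_l$, the measure of failure is at most $\exp(O(n^{0.7}))e^k/S=o(1)$.
\end{proof}

From now on we also assume the conclusions of Lemma~\ref{lem:peaks}. Let $\{u_l\}$ be a maximal subset of $\{M>0\}\setminus\mathcal A$ whose points are more than $e^{-k}$ apart. Put
\[ J_l:=\{t\in\mathcal G\setminus\mathcal A:|t-u_l|<e^{-k-\ell}\},\qquad\Omega:=(\mathcal G\setminus\mathcal A)\setminus\bigcup_lJ_l,\qquad c_l(g):=\int_{J_l}Dg\,e^{itv}dt .\]
By the definition of $\mathcal A$, each point of $\Omega$ is at distance more than $e^{-k}$ from every $u_l$. By maximality, $M=0$ on $\Omega$.

Let $\sigma$ be a symmetric random variable, independent of $v$, with $\EE\sigma^2\ll S^2$ and with characteristic function supported in $[-1/S,1/S]$. The law of $v+\sigma$ is within $L^{-1/3}$ of that of $v$ in total variation, and its density is $\gg1/L$ within distance $2$ of $I$. For bounded $g$ supported in $\Ja$, \eqref{eq:planc} gives
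\begin{equation}\label{eq:decomp}
\int Dg\,e^{it(v+\sigma)}dt=\sum_lc_l(g)e^{iu_l\sigma}+\int_\Omega Dg\,e^{it(v+\sigma)}dt+\text{error},
\end{equation}
where the error has mean square $O(\exp(-n^{0.14}))$. By Lemma~\ref{lem:peaks}(b), \emph{the $e^{iu_l\sigma}$ have the same joint moments as independent Steinhaus variables, up to order $n^{0.1}$.}

\begin{lem}\label{lem:energy}
Let $w$ be a window and $\epsilon\in\{0,1\}$. On the events above, the quantities
\[ \Big|\sum_lc_l(Mw)\overline{c_l(M^\epsilon w)}-2\pi\int\rho_NM^{1+\epsilon}|w|^2\Big|\qquad\text{and}\qquad\max_l|c_l(Mw)|^2\]
have $\EE_q\EE_v$-mean $O(\exp(-n^{0.09}))$.
\end{lem}
\begin{proof}
Let $K$ be real, smooth at scale $1$ and supported in $[-1,1]$, with $\int K^2=1$. Put
\[ A_u(g):=\int D(t)g(t)K(S(t-u))e^{itv}dt.\]
By \eqref{eq:planc}, the $\EE_v$-mean of $S\int|A_u(g)|^2du$ is $O(nH_1)$, and that of
\[ S\int\Big|A_u(g)-\sum_lK(S(u_l-u))c_l(g)\Big|^2du\]
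is $O(\exp(-n^{0.14}))$. In the last integral, $u$ runs over $\RR$ if $g=Mw$, and over the $1/S$-neighbourhoods of the $u_l$ if $g=w$.

So the sum in the lemma may be replaced by $S\int A_u(Mw)\overline{A_u(M^\epsilon w)}du$. This equals $T_b(v)$ for a kernel supported in $|t-t'|\le2/S$, with $b(t,t)=M^{1+\epsilon}|w|^2$. Apply Lemma~\ref{lem:large}, and then Lemma~\ref{lem:small} to pass from level $N(v)$ to level $N$. Note that $N(v)-N\ll\tau^3$. By \eqref{eq:2pt} and (i), both mean square errors are $O(\exp(-N^{0.1}))$.

Lemma~\ref{lem:large}, applied to $|A_u(Mw)|^2$, gives the same bound for the mean of $S\int|A_u(Mw)|^4du$. This controls the maximum.
\end{proof}

\subsection{Counting the zeros}
Let $w_0(t):=\Gamma(1+it)(2\pi)^{-1-it}$, so that $|w_0(t)|^2$ is a constant multiple of $t/\sinh\pi t$. Mellin inversion gives $\varphi(z)=\int_\RR D(t)w_0(t)e^{itz}dt$ for $z$ within distance $1.1$ of $I$, up to an error negligible in $L^2(\PP_q)$. A fixed real combination $\sum\alpha_j\varphi(v+s_j)$ is therefore $2\Re\int_0^\infty Dw\,e^{itv}dt$, where $w=w_0\sum\alpha_je^{its_j}$.

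Truncate $w$ to a window supported in $[1/N,\tau^2]$ and insert $M$. By \eqref{eq:planc} and \eqref{eq:rest}, with high probability this changes $N^{1/4}\sum\alpha_j\varphi(v+s_j)$ by a function of mean square at most $n^{-0.03}$. By \eqref{eq:decomp}, it remains to study
\[ W:=2N^{1/4}\Re\sum_lc_l(Mw)e^{iu_l\sigma}.\]
Fix $v$. By Lemma~\ref{lem:energy}, for all $v$ outside a set of proportion $O(1/n)$, the variance of $W$ is $4\pi\mu_N(|w|^2)+o(1)$, and each summand is $O(1/n)$. Up to an even order $s\sim n^{0.1}$, the moments of $W$ agree with those of a sum of independent variables, which is sub-Gaussian. When the variance is bounded, the two characteristic functions at $\xi$ differ by at most $(C|\xi|/\sqrt s)^s$. We draw three conclusions. They hold outside a set of forms of arbitrarily small measure, with constants depending on that measure.

First, the finite-dimensional distributions of $N^{1/4}\varphi(v+\cdot)$ are asymptotic to those of the stationary Gaussian process with covariance $4\pi\int\cos(st)|w_0(t)|^2\mu_N(dt)$.

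Second, since $1/\mu_N(|w_0|^2)$ is tight, Esseen's inequality gives
\[ \PP_v\big(N^{1/4}|\varphi(v)|\le\delta\big)\ll\delta+n^{-0.01}.\]

Third,
\[ \EE_v\sup_{|z-v|\le1}N^{1/2}|\varphi(z)|^2\ll1.\]
To see this, apply \eqref{eq:rest}, \eqref{eq:decomp} and Lemma~\ref{lem:energy} to $w=w_0e^{\eta t}$, integrate over $|\eta|\le1.1$, and use subharmonicity. Here $|w|^2\ll e^{-t/2}$.

Jensen's formula gives $2^{Z(v)}\le\sup_{|z-v|\le1}|\varphi(z)|/|\varphi(v)|$. Hence $\PP_v(Z(v)\ge H)\ll2^{-H/2}+n^{-0.01}$, and so $Z(v)\one_{\{Z(v)\le n^{0.001}\}}$ is uniformly integrable.

Now take any sequence of forms for which the three conclusions hold. Along a subsequence, $|w_0|^2\mu_N$ converges, together with its second moment, to a non-zero measure. By Montel's theorem, $N^{1/4}\varphi(v+\cdot)$ converges in law to the corresponding Gaussian process, as a holomorphic function on the unit disc. Almost surely, this process has no multiple real zero and does not vanish at $\pm\frac12$. By Hurwitz's theorem and conjugation symmetry, $Z(v)$ converges in law to its number of zeros in $[-\frac12,\frac12]$, and so does the number of simple zeros. By the Rice formula \cite[Chapter 3]{AW}, the mean of this number is $\lim\kappa(\mu_N)$. This proves Proposition~\ref{prop:bulk}. \qed

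\section{Excluding clusters: proof of Proposition \ref{prop:tail}}\label{sec:tail}
\subsection{Many zeros force many small sums}
Fix an even function $U\ge0$, not identically zero, smooth at scale $1$ and supported in $[-1,1]$. Let $\widehat U(\xi):=\int U(s)e^{i\xi s}ds$ and
\[ X_t(v):=\sum_m\frac{\lambda(m)}{m^{1/2+it}}U(\log m-v).\]
For $R_r\le v\le L/2-R_r$ we have, up to an error negligible in $L^2(\PP_q)$,
\begin{equation}\label{eq:Xt}
X_t(v)=\frac1{2\pi}\int D_r(t')\widehat U(t'-t)e^{i(t'-t)v}dt'.
\end{equation}
Inside kernels we cut $\widehat U$ off smoothly at $n^{10}$. This too has a negligible effect.

\begin{lem}\label{lem:flat}
Let $0\le v_0\le0.6L$, $1\le\Lambda\le H\le L^2$ and $\log^2H\le P\le\sqrt H$, with $H$ large. Outside a set of $\PP_q$-measure $O(e^{-cP})$, the inequality $Z(v_0)\ge PH^2/\Lambda$ implies
\begin{equation}\label{eq:flat}
|X_t(v)|\le e^{-cP}\qquad(|t|\le2H)
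\end{equation}
for all $v$ with $|v-v_0-\log\Lambda|\le1$.
\end{lem}
\begin{proof}
Let $h(z):=(\Im z)|f(z)|$. By \eqref{eq:LS}, $\EE_qh(z)^2\ll1$ when $\Im z\ge q^{-0.9}$. Map the upper half-plane to the unit disc, sending $ie^{-v_0}$ to $0$. Then $h=(1-|\zeta|^2)|G(\zeta)|$, where $G$ is holomorphic and has at least $Z(v_0)$ zeros in $|\zeta|\le\frac12$.

Let $\delta:=c\Lambda/H^2$. Dividing by the Blaschke factors of the disc of radius $1-\delta$, we obtain
\[ \max_{|\zeta|\le1-2\delta}|G|\le e^{-c\delta Z(v_0)}\max_{|\zeta|\le1-\delta}|G| .\]
By subharmonicity, the last maximum has mean square $H^{O(1)}$. So $h\le e^{-cP}$ on the smaller disc, outside the exceptional set. With $y:=e^{-v_0}/\Lambda$, that disc contains the points $y(u+i)$ for $|u|\le CH$.

By Fourier inversion, $X_t(v)=y^{it}\int yf(y(u+i))g(u)\,du$, where $g$ is the Fourier transform of $\xi^{-1-it}e^{2\pi\xi}U(\log(\xi/y)-v)$. We have $g\ll1$. Repeated integration by parts gives $g(u)\ll\exp(-c\sqrt{|u|})$ for $|u|\ge CH$, and Markov's inequality deals with this range.
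\end{proof}

Call $v$ \emph{$H$-flat} if \eqref{eq:flat} holds. We take $P=\tau^{11}$ in Section~\ref{ss:mid} and $P=n^3$ afterwards. Let
\[ R(v):=\min(v,L/2-v),\qquad R_0:=L^{0.01}.\]
For $R(v)\ge2R_0$ we use Lemma~\ref{lem:flat} with $\Lambda=H$. Up to a shift by $\log H$ and a set of expected measure $O(Le^{-cP})$, the set $\{Z\ge PH\}$ then consists of $H$-flat points. We shall show that, with high probability,
\begin{equation}\label{eq:goal}
\sum_HPH\cdot\operatorname{meas}\{v:v\text{ is $H$-flat}\}=o(L),
\end{equation}
with $H$ running over powers of $2$, in each of the following ranges:
\begin{enumerate}
\item $v\in I$ and $n^{0.0005}\le H\le H_1$;
\item $v\in I$ and $\sqrt{H_1}\le H\le L^{1.1}$;
\item $R_0\le R(v)\le3R_{N_q}$ and $e^{\tau^2}\le H\le L^{1.1}$.
\end{enumerate}
This suffices for $R(v)\ge2R_0$. Indeed, the points with $R(v)\le2R_{N_q}$ and $Z(v)\ll n^3e^{\tau^2}$ contribute $o(L)$ trivially. Also, the last term of \eqref{eq:goal} shows that $\{Z\ge n^3L^{1.1}\}$ has measure $o(1)$. But if $Z\ge2x$ at one point, then $Z\ge x$ on an interval of length $\frac12$. So larger values of $Z$ do not occur. The range $R(v)\le3R_0$ is treated in Section~\ref{ss:tips}.

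\subsection{Clusters of moderate size}\label{ss:mid}
Consider the first range, with the notation of Section~\ref{sec:gauss}. Choose $\asymp H\tau^{-20}$ points $t\in[H/2,H]$, spaced $3\tau^{20}$ apart. Let $w_t$ be $\widehat U(\cdot-t)/2\pi$, cut off smoothly at distance $\tau^{20}$. The cutoff changes \eqref{eq:Xt} by $\exp(-c\tau^{10})$ in mean square. Call $t$ \emph{good} if
\[ \int\rho_NM|w_t|^2\ge n^{-0.51}\qquad\text{and}\qquad\int_\Omega|w_t|^2d\nu\le n^{-0.53}.\]
By Proposition~\ref{prop:chaos}(b) and \eqref{eq:rest}, each $t$ is good outside a set of measure $O(n^{-c})$. So with high probability, for every $H$ in the range, the number $m$ of good points is $\gg H\tau^{-20}$.

For good $t$ put
\[ G_t:=\sum_lc_l(w_t)e^{iu_l\sigma},\qquad V_t:=\sum_l|c_l(w_t)|^2,\qquad Y_t:=\int_\Omega D(t')w_t(t')e^{it'(v+\sigma)}dt'.\]
By Lemma~\ref{lem:energy} and Cauchy--Schwarz, $V_t\gg n^{-0.51}$ for all good $t$. By \eqref{eq:decomp}, if $v+\sigma$ is $H$-flat then $|G_t+Y_t|\le1/n$ for all good $t$. With high probability, both statements hold outside a set of $(v,\sigma)$ of probability $H_1^{-3}$. Flatness then forces one of the two events
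\[ \Big|\sum_t\Big(\frac{|G_t|^2}{V_t}-1\Big)\Big|\ge\frac m2,\qquad\Big|\sum_t\frac{Y_t\overline{G_t}}{V_t}\Big|\ge\frac m4 .\]

Fix $v$. Different $t$ involve different $u_l$. So the first sum has the fourth moment of a sum of independent centred variables, which is $O(m^2)$. The first event therefore has probability $O(m^{-2})$.

In the second sum, the terms $Y_te^{-iu_l\sigma}$ are orthogonal for distinct $l$. Indeed, the frequencies in an inner product have the form $\xi-\xi'+u_{l'}-u_l$ with $\xi,\xi'\in\Omega$, and Lemma~\ref{lem:peaks}(b) applies with $t_s=u_l$. The mean square of the second sum is thus $\sum_t\EE|Y_t|^2/V_t$. By \eqref{eq:planc}, this averages over $v$ to $O(mn^{-0.02})$.

The proportion of $H$-flat points is consequently $\ll\tau^{40}H^{-2}+\tau^{20}n^{-0.02}H^{-1}$. There are $O(\tau^5)$ values of $H$, so \eqref{eq:goal} follows.

\subsection{Large clusters}
Consider the second range, again with $N=N_q$ and $D=D_N$. Here $e^{O(\tau^3)}=H^{o(1)}$, so the levels above $N$ change our moment bounds only by factors $H^{o(1)}$. We assume the derivative bound of Lemma~\ref{lem:reg} for $|t|\le L^2$. We shall select a few very high peaks. Their contribution varies slowly with $v$, and the rest of the spectrum is rarely large enough to cancel it.

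Put $h:=\lfloor0.3\log H\rfloor$, $N_1:=N-h$ and $j_0:=\lfloor\tau^{5/2}\rfloor$. Let $M$ now enforce
\[ |\beta_{j_0}-j_0|\le j_0/100,\qquad\beta_j\ge-h^{2/3}\ \ (j_0\le j\le N_1),\qquad|\beta_j+j-N_1|\le h^{2/3}\ \ (N_1\le j\le N).\]
We include in $M$ a smooth bump function supported in $[H/2,H]$. Let $\bar Y:=\EE[\int\rho_NM\mid\Fa_{j_0}]$.

Under $\PP_t$, the walk respects the barrier up to level $N_1$ and ends with $|\beta_{N_1}|\le h^{2/3}/2$ with probability $\gg n^{-2}$. It then follows the prescribed line with probability $e^{-h}H^{o(1)}$. To see this, tilt further by $|F_N/F_{N_1}|^2$, which has $\PP_t$-mean $e^{3h}n^{O(1)}$. By Lemma~\ref{lem:gauss}(a) the event becomes typical, and on it the tilting factor is $e^{4h}H^{o(1)}$. As in \eqref{eq:basicmean}, it follows that
\begin{equation}\label{eq:Ybar}
\bar Y\ge H^{1-o(1)}e^{-h}
\end{equation}
outside a set of measure $O(e^{-cj_0})$.

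We have $\one_M(t)\le H^{o(1)}e^{-2N-6h}|F_N(t)|^2|F_N(t)/F_{N_1}(t)|^2$. For $k\ge j_0$ we may also insert the factor $e^{2\beta_k(t)+2(k-N_1)^+}$. Levels below $j_0$ only contribute $H^{o(1)}$. So Lemma~\ref{lem:gauss}(a) gives, with $k:=\min(j,d(t,t'))$,
\begin{equation}\label{eq:ramp}
\EE\one_M(t)\le H^{o(1)}e^{-N-3h},\qquad\EE[\one_M(t)\rho_j(t')]\le H^{o(1)}e^{-N-3h+k+2(k-N_1)^+}.
\end{equation}
On the support of $M$ we have $\rho_N=e^{N+2h}H^{o(1)}$.

Let $b(t,t'):=M(t)\widehat U(t-t')$. By \eqref{eq:Xt}, $T_b(v)$ equals $2\pi\int DM\,\overline{X_t(v)}\,dt$ up to a negligible error. With high probability $\int|DM|\le L^{O(1)}$, so $T_b(v)$ is negligible at flat points. Split $\widehat U=K_1+K_2$ smoothly, with $K_1$ supported in $|\xi|\le2e^{-N_1}$ and $K_2$ in $|\xi|\ge e^{-N_1}$. Write $T_b=T_1+T_2$ accordingly.

\paragraph{The term $T_1$ is large for every $v$.}
Let $E(v):=T_1(v)-2\pi\widehat U(0)\bar Y$. Then $\sup_I|E|^2\ll L^{-1}\int_I|E|^2+L\int_I|E'|^2$. The kernel of $E'$ has an extra factor $i(t-t')$. By Lemmas \ref{lem:small} and \ref{lem:large} and by \eqref{eq:ramp},
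\[ \EE_q\sup_I|E|^2\le H^{o(1)}\sum_{N_1\le d\le N}He^{-h}e^{2(d-N_1)}e^{2(N-d)}=H^{1.3+o(1)}.\]
By \eqref{eq:Ybar}, $\bar Y^2\ge H^{1.4-o(1)}$. Hence $|T_1|\gg\bar Y$ on all of $I$, outside a set of measure $O(H^{-c})$.

\paragraph{The term $T_2$ is rarely large.}
Let $h':=0.06\log H$. Call $(t,t')$ \emph{bad} if $M(t)>0$, if $e^{-N_1}\le|t-t'|\le n^{10}$, and if $\beta_j(t')<-h'$ for some $j\le N$. With $d=d(t,t')$, a bad pair thickens to a rectangle of area $N^{-2}e^{-N-\max(j,d)}$. Also $\one_{\{\beta_j<-h'\}}\ll\rho_je^{-j-2h'}$. By \eqref{eq:ramp}, a bad pair exists only on a set of measure
\[ H^{o(1)}\sum_{j,d}e^{N+\max(j,d)}\cdot He^{-d}\cdot e^{-N-3h+\min(j,d)}e^{-j-2h'}=H^{-0.02+o(1)}.\]
Let $M'$ enforce $\beta_j\ge-h'-1$ for $j\le N$, and put $Y_t(v):=\int D(t')M'(t')K_2(t-t')e^{it'v}dt'$. If there is no bad pair, H\"older's inequality gives
\begin{equation}\label{eq:holder}
|T_2(v)|^4\le\Big(\int|DM|^2\Big)^2\cdot\int\one_M\cdot\int\one_M(t)|Y_t(v)|^4dt .
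\end{equation}
By \eqref{eq:ramp}, the first two integrals have means at most $LH^{1+o(1)}e^{-h}$ and $H^{1+o(1)}e^{-N-3h}$.

For the third, apply Lemma~\ref{lem:large} to $|Y_t(v)|^2$ times a multiplier majorising $\one_M(t)$. This reduces us to a three-point estimate. Let $d':=d(t,t')$ and $d'':=\max(d(t,t''),d(t',t''))$. On the support of the kernel,
\[ \EE[\one_M(t)\one_{M'}(t')\rho_N(t')\rho_N(t'')]\le H^{o(1)}e^{-N-3h+d'+d''+2h'}.\]
This is proved like \eqref{eq:ramp}. We insert $e^{2\beta_{d'}(t)}$, and also $e^{2\beta_{d''}(t)}$ or $e^{2(\beta_{d''}(t')+h')}$ according to which point attains the maximum in $d''$. Integrating over $t'$ and $t''$ cancels the factor $e^{d'+d''}$. So the third integral in \eqref{eq:holder} has mean at most $H^{1+o(1)}e^{-N-3h+2h'}$.

We lose a factor $H^{0.01}$ in each use of Markov's inequality. Outside a set of measure $O(H^{-c})$ we obtain
\[ \EE_v|T_2(v)|^4\le H^{4.04+o(1)}e^{-8h+2h'}\le H^{-1.04+o(1)}\bar Y^4.\]
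At a flat point $|T_2|\gg\bar Y$. So the proportion of $H$-flat points is at most $H^{-1.03}$. The exceptional measures sum over $H$ to $o(1)$, and \eqref{eq:goal} follows.

\subsection{Near the ends}\label{ss:edge}
Consider the third range. Let $r:=\lfloor\log R(v)-\tau^2\rfloor$ and $j_0:=\lfloor\tau^{5/2}\rfloor$. Let $M$ be the basic multiplier $M_{j_0,r}$ times a bump function on $[H/2,H]$. Define $\bar Y$ and $b=M(t)\widehat U(t-t')$ as above, and form $T_b$ with $D_r$. Again $T_b(v)$ is negligible at flat points.

By \eqref{eq:basicmean}, with high probability $\bar Y\gg He^{-1.02j_0}/n$ for all $O(n^2)$ pairs $(r,H)$. We have $e^{N(v)-r}\ll L/R(v)$. So Lemma~\ref{lem:large}, \eqref{eq:basic2} and \eqref{eq:basicvar} give
\begin{equation}\label{eq:edge}
\EE_q|T_b(v)-2\pi\widehat U(0)\bar Y|^2\lesssim H\Big(e^{-0.98j_0}+\frac L{R(v)}e^{-2.78j_0}\Big).
\end{equation}
By Chebyshev's inequality, the left-hand side of \eqref{eq:goal} has mean
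\[ \lesssim\int_{R_0\le R(v)\le3R_{N_q}}\Big(e^{1.1j_0}+\frac L{R(v)}e^{-0.7j_0}\Big)dv\lesssim L\big(e^{1.1j_0-\tau^3}+e^{-0.7j_0}\big)\]
on this event. This is $o(L)$, as required.

\subsection{At the ends}\label{ss:tips}
It remains to show that $\varphi$ has $o(L)$ zeros with $R(v)\le3R_0$. By Lemma~\ref{lem:flat}, a cluster of zeros produces a whole interval of flat points. So it is enough to bound the measure of the flat points by $o(1)$.

\paragraph{The cusp.}
The function $e^{-2\pi iz}f(z)$ is a power series in $\zeta=e^{2\pi iz}$. It has constant term $1$ and is $O((1-|\zeta|)^{-3})$. By Jensen's formula, $\varphi$ has $O(n\sqrt L)$ zeros with $v\le n/2$.

Let $n/3\le v\le4R_0$, $H:=L^{1/4}$ and $\Lambda:=1$. Let $\omega\ge0$ be a bump function on $[-1,1]$ of integral $1$, and expand $H^{-1}\int\omega(t/H)|X_t(v)|^2dt$. The diagonal terms contribute at least
\[ \sum_p\frac{1+\lambda(p^2)}pU(\log p-v)^2 .\]
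By \eqref{eq:LS}, this is $\gg1/v$ outside a set of measure $O(v^2e^{-v})$. By the Hecke relations, \eqref{eq:LS} and Cauchy--Schwarz, the other terms have mean square
\[ \ll\sum_{\substack{a\ne a'\\a,a'\ll e^v}}\frac{d_2(a)^2}{aa'}\big|\widehat\omega(H\log(a/a'))\big|^2\ll\frac{v^4}H .\]
The expected measure of the flat points is therefore $\ll\int(v^2e^{-v}+v^6/H)\,dv=o(1)$. So with high probability $Z(v)\ll n^3\sqrt L$ here, and this range contains $o(L)$ zeros.

\paragraph{The point of symmetry.}
Let $H:=L^{0.54}$ and $\Lambda:=L^{0.1}$. Let $\omega\ge0$ be a bump function supported in $[H/4,2H]$ and equal to $1$ on $[H/3,3H/2]$. Put $Q(v):=\int\omega(t)|X_t(v)|^2dt$.

We first bound $Q$ from below at $v_1:=L/2-\sqrt L$. The estimate \eqref{eq:edge} holds equally with $U^2$ in place of $U$. As $H\ge L^{0.04}\cdot L/R(v_1)$, it gives $|T_b(v_1)|\ge HL^{-o(1)}$ with high probability. For this kernel, $T_b(v_1)$ is a constant multiple of $\int X_t^M(v_1)\overline{X_t(v_1)}\,dt$, where $X_t^M$ is defined by \eqref{eq:Xt} with $D_rM$ in place of $D_r$. By the mean in Lemma~\ref{lem:large}, $\EE_q|X_t^M(v_1)|^2\ll1$. The points $t$ with $\omega(t)\ne1$ make a negligible contribution. So Cauchy--Schwarz gives $Q(v_1)\ge HL^{-o(1)}$ with high probability.

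Next let $v,v'=L/2+O(\sqrt L)$ and $\Delta:=1+|v-v'|$. The kernel of $Q(v)-Q(v')$ has the factor $1-e^{i(v'-v)(t-t')}$, which vanishes on the diagonal. By the last part of Lemma~\ref{lem:large} and by Lemma~\ref{lem:gauss}(a),
\[ \EE|Q(v)-Q(v')|^2\lesssim H\int\frac{\min(1,\Delta^2\xi^2)}{\xi^2}\,d\xi\ll H\Delta .\]
Moreover, $Q(v)$ is a polynomial of length $O(e^{2v})$. By \eqref{eq:LS}, we get $\EE_q|Q(L/2)-Q(v_1)|^2\lesssim H\sqrt L$. Hence $Q(L/2)\ge HL^{-o(1)}$ with high probability.

For $L/2-4R_0\le v\le L/2+\log\Lambda+2$, \eqref{eq:LS} gives $\EE_q|Q(v)-Q(L/2)|^2\lesssim\Lambda^2HR_0$. On the event just found, the expected measure of the flat points in this range is at most $L^{o(1)}\Lambda^2R_0^2/H=o(1)$. So with high probability $Z(v)\ll n^3H^2/\Lambda=n^3L^{0.98}$ for $L/2-3R_0\le v\le L/2$. This range contains $O(n^3L^{0.99})$ zeros, and Proposition~\ref{prop:tail} is proved. \qed

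\appendix
\section{Mean values of Hecke polynomials}
Both parts of the next lemma are standard.
\begin{lem}\label{lem:sieve}
Let $Q=\sum_{m\le Y}a_m\lambda(m)$. Then $\EE_q|Q|^2\ll(1+Y/q)\sum|a_m|^2$. For each $k\ge2$ there is $C_k$ such that $\|Q\|_{L^k(\PP)}^2\le\sum|a_m|^2d_2(m)^{C_k}$.
\end{lem}
\begin{proof}
Each point of the upper half-plane has $O(1+Y/q)$ translates under $\Gamma_0(q)$ in the region $0\le\Re z<1$, $\Im z\ge1/Y$ \cite[Lemma 2.10]{Iw}. Integrate $|g|^2$ over this region, for a cusp form $g=\sum b_m\sqrt m\,e^{2\pi imz}$ of weight $2$. This gives $\sum_{m\le Y}|b_m|^2\ll(1+Y/q)\|g\|^2$. Since $\mathcal H_q$ is an orthogonal basis, the first claim is the dual inequality.

For a single prime, write $Q=a_1+Q_1$ with $\EE Q_1=0$. Then $\|Q\|_k^2\le|a_1|^2+O_k(\|Q_1\|_k^2)$. Also $\|Q_1\|_\infty^2\le\sum_{j\ge1}(j+1)^4|a_{p^j}|^2$. Minkowski's inequality extends the bound to several primes, one prime at a time.
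\end{proof}

\end{document}
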